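\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ST}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Out}{Out}

\title{The number of Anosov flows on a graph manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of Anosov flows on a graph manifold, counted up to orbit equivalence, is always finite and can be any natural number. Finiteness holds for all pseudo-Anosov flows, with no transitivity or orientability hypothesis and without passing to a cover. This proves the Finiteness Conjecture for graph manifolds. The exact values come from a classification of the Anosov flows on graph manifolds built from two trefoil exteriors.
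\end{abstract}

\maketitle

\section{Introduction}

Anosov flows are the basic models of uniformly chaotic motion, and in dimension three they are strongly constrained by the manifold that carries them. On a Seifert fibered manifold such a flow is a finite cover of a geodesic flow \cite{Ghys,Bar96}, and on a Sol manifold it is a suspension \cite{Plante}. On circle bundles the flows have even been counted: if there are any, there are one or two \cite{BF22}.

Essential tori allow much more freedom. Barbot and Fenley showed that they can be put in good position with respect to an Anosov or pseudo-Anosov flow, and described the flow in each Seifert fibered piece \cite{BF13,BF15,BF21}. Going the other way, Handel and Thurston \cite{HT} and later B\'eguin, Bonatti and Yu \cite{BBY} made new flows by assembling pieces along tori.

How many flows can one manifold carry? The first manifolds with arbitrarily many appear in \cite{BBY}, and Bowden and Mann found hyperbolic ones \cite{BoM}. Clay and Pinsky \cite{CP} proved that two trefoil exteriors suffice: for each $n$ they glue these into a graph manifold $M_n$ with at least $n+1$ Anosov flows. Further families are given in \cite{PS,PoS}. All of these are lower bounds.

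The Finiteness Conjecture predicts that a closed three-manifold never carries infinitely many pseudo-Anosov flows. It is known for contact Anosov flows \cite{BM24}. Gabai and Li recently proved it for hyperbolic manifolds \cite{GL}, and Bowden and Colin gave an independent proof for Anosov flows on those manifolds \cite{BC}. The case of graph manifolds was proposed by Barbot and Fenley in \cite{BF21}. The closest result is due to Barthelm\'e and Paulet \cite{BP}: the \emph{transitive} flows on a graph manifold fall into finitely many classes \emph{after lifting to a finite cover}. They avoid the cover only under extra hypotheses on the pieces and on the position of the tori. We remove both restrictions, and we replace the lower bound of Clay and Pinsky by an exact count.

\begin{theorem}\label{thm:finite}
Every graph manifold supports only finitely many pseudo-Anosov flows, up to orbit equivalence.
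\end{theorem}

\begin{theorem}\label{thm:exact}
For every integer $n\geq0$ there is a graph manifold, made of two trefoil exteriors, that supports exactly $n$ Anosov flows up to orbit equivalence.
\end{theorem}

Together these determine the possible numbers of Anosov flows on a graph manifold. Theorem \ref{thm:exact} follows from Theorem \ref{thm:trefoil}, which lists the Anosov flows on every graph manifold made of two trefoil exteriors. It also shows that $M_n$ has exactly $n+1$.

The proof takes place in the orbit space. The theorems of Barbot and Fenley attach a pattern of lozenges to each piece. We first show that these patterns determine the flow, by following the itineraries of leaves. Itineraries were used in this way in \cite{BF15} when all pieces are periodic. For transitive flows, a gluing theorem of the same kind is proved in \cite{BP} by means of free homotopy classes of periodic orbits. Next, an Euler number identity bounds the size of the patterns. Finally, automorphisms of the fundamental group reduce the patterns to a finite list. Each step is equivariant under the whole fundamental group, which is why no cover appears in the conclusion. For the trefoils we use Barbot's description of flows by lifted Fuchsian actions \cite{Bar96}, and we construct the flows by the method of \cite{HT,CP}.

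\section{Background}

\subsection{Graph manifolds}
A \emph{graph manifold} is a closed aspherical three-manifold $M$, orientable or not, which is not geometric and whose JSJ pieces are all Seifert fibered. Put $\Gamma=\pi_1(M)$. Every automorphism of $\Gamma$ is induced by a homeomorphism \cite{Wal,Heil}. There is a characteristic subgroup $\Gamma_0$, of finite index $N$, whose cover $M_0$ is orientable and has JSJ pieces $\Sigma\times S^1$, with $\Sigma$ orientable and $\chi(\Sigma)<0$ \cite{KL}. We orient $M_0$ and the surfaces $\Sigma$, and orient the circles so that each piece has the product orientation.

Let $\TT$ be the Bass--Serre tree of this decomposition. It is canonical, so $\Gamma$ acts on it. We write $\Gamma_x$ for a stabilizer and put $G_x=\Gamma_x\cap\Gamma_0$. For a vertex $v$ we have $G_v=F_v\times\langle h_v\rangle$, where $F_v=\pi_1(\Sigma_v)$. For an edge $e=(v,w)$, the elements $h_v$ and $h_w$ are independent in $G_e\cong\Z^2$. Distinct edges $e,e'$ at $v$ satisfy $G_e\cap G_{e'}=\langle h_v\rangle$. Hence no nontrivial element of $\Gamma_0$ fixes three consecutive edges, and the stabilizer in $\Gamma_0$ of an end of $\TT$ is cyclic.

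\subsection{The orbit space}
Let $\phi$ be a pseudo-Anosov flow on $M$, in the sense of \cite{BF13}. This includes Anosov flows. The space $\OO$ of orbits in the universal cover $\widetilde M$ is a plane, with an action of $\Gamma$ and with invariant stable and unstable foliations. We use the following facts; see \cite{Bar95,BM,BBM}.
\begin{enumerate}
\item[(O1)] Two flows are orbit equivalent if there is a $\Gamma$-equivariant homeomorphism of their orbit spaces that respects both foliations.
\item[(O2)] A stable and an unstable leaf meet at most once, and point stabilizers are cyclic. In each foliation the leaves with nontrivial stabilizer are dense. An element $g\neq1$ that fixes a leaf fixes a point on it, and it expands one leaf through that point and contracts the other. In particular, $g$ cannot fix all leaves meeting a transverse arc.
\end{enumerate}
For an automorphism $\theta$ of $\Gamma$, let $\phi^\theta$ be the pullback of $\phi$ by a homeomorphism inducing $\theta$. Its orbit space is $\OO$, with $g$ acting as $\theta(g)$.

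A \emph{lozenge} is an open rectangle $L=I^s(L)\times I^u(L)$ in $\OO$ with two opposite corners in $\OO$ and the other two at infinity. Here $I^s(L)$ and $I^u(L)$ are the intervals of stable and of unstable leaves meeting $L$, and the sides of $L$ are half-leaves issuing from its two corners. An ordering of the corners orients both intervals. Distinct lozenges with a common corner share at most one side.

A \emph{chain} is a bi-infinite sequence of distinct lozenges, each sharing one corner with its predecessor and the other with its successor. We view it as a simplicial line. A \emph{scalloped region} is an open product $A^s\times A^u\subset\OO$ of two lines of leaves, cut into consecutive intervals $I_i$ and $J_j$ with $i,j\in\Z$, such that $(I_i\times A^u)_i$ and $(A^s\times J_j)_j$ are chains. Consecutive lozenges share a stable side in the first chain and an unstable side in the second. We need one more fact \cite{BF13,BM}.
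\begin{enumerate}
\item[(O3)] Either $G_e$ preserves a unique chain, and its elements with a fixed point lie in one cyclic subgroup, or $G_e$ preserves a scalloped region, and its only invariant chains are the two chains of that region.
\end{enumerate}

Let $C$ be a $G_e$-invariant chain. Its lozenges are pairwise disjoint. Over each of them lies a strip in $\widetilde M$, the lift of a Birkhoff annulus, which is bounded by the two corner orbits and crosses each orbit of the lozenge once. Chosen equivariantly, the strips form a properly embedded \emph{Birkhoff plane} at bounded distance from the JSJ plane of $e$. Its two sides thus correspond to the two components of $\TT\setminus e$. An orbit in a lozenge of $C$ crosses the plane exactly once, and any other orbit that is not a corner lies on one side. Neither the direction of crossing nor this side depends on the choice of strips.

\subsection{The Seifert pieces}
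A vertex $v$ is \emph{periodic} if a nontrivial power of $h_v$ fixes a point of $\OO$, and \emph{free} otherwise. We apply the theorems of Barbot and Fenley to the lifted flow on $M_0$.

\begin{theorem}[{\cite[Theorem F]{BF13}}]\label{thm:periodic}
If $v$ is periodic, there is a $G_v$-invariant tree $Z_v$ whose edges are lozenges and whose vertices are their corners. Strips over these lozenges project to a finite union of Birkhoff annuli in $M_0$, with disjoint embedded interiors, a small neighborhood of which is isotopic to $\Sigma_v\times S^1$.
\end{theorem}

We prune $Z_v$ until it has no vertex of valence one. It is then the minimal invariant subtree of the tree of all lozenges fixed by powers of $h_v$, so it is canonical. The central element $h_v$ has a fixed point in this tree and hence acts trivially on it. Since point stabilizers are cyclic, $F_v$ acts freely.

For free vertices we spell out the model of \cite{BF21}. Fix, independently of the flow, a hyperbolic metric with geodesic boundary on $\Sigma_v$, so that $G_v/\langle h_v\rangle\cong F_v$ is a Fuchsian group. Identify the universal cover of the oriented circle $\partial\HH^2$ with $\R$, with deck transformation $\tau(x)=x+1$. Let $K\subset\R$ be the preimage of the limit set. The components of $\R\setminus K$ are the \emph{gaps}, and the $\tau$-orbits of gaps correspond to the edges at $v$.

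\begin{theorem}[{\cite[Main theorem]{BF21}}]\label{thm:free}
If $v$ is free, the axes $A^s_v$ and $A^u_v$ of $h_v$ in the two leaf spaces are lines. They can be identified with $\R$ so that the following hold.
\begin{enumerate}
\item[(a)] The group $G_v$ preserves both copies of $K$, and acts on them by one lift $\rho$ of the Fuchsian action. Moreover $\rho(h_v)=\tau^{k_v}$ with $k_v\ne0$.
\item[(b)] The set
\[
\Omega_v=\{(x,y)\in A^s_v\times A^u_v : \text{the intervals } ]y,x[ \text{ and } ]x,y+1[ \text{ both meet } K\}
\]
is an open subset of $\OO$. It is the projection of the interior of a submanifold of $\widetilde M$, the core, which is bounded by one Birkhoff plane for each edge at $v$.
\item[(c)] Each gap $J=\,]a,b[$ is cut into an odd number of open intervals $I$ in $A^s_v$, and into an odd number of open intervals $I'$ in $A^u_v$. The flow leaves the core through the lozenges $I\times\,]b-1,a[$ and enters it through the lozenges $]b,a+1[\,\times I'$. The corresponding chain runs through the outgoing lozenges of $J$, then the incoming ones of $J$, then the outgoing ones of $J+1$, and so on, each block in increasing order. Consecutive outgoing lozenges share a stable side, and consecutive incoming ones share an unstable side.
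\end{enumerate}
\end{theorem}

When no gap is cut, this is a cover of the geodesic flow, and $x,y$ are the forward and backward endpoints of a geodesic. We call a corner between an outgoing and an incoming lozenge a \emph{switch}. The switches are the points $(b,a)$ and $(a+1,b)$, and the two lozenges at a switch share no side.

\section{Walls and chambers}

Let $\ST$ be the tree obtained from $\TT$ by subdividing each edge whose ends are both free or both periodic. The \emph{walls} of $\ST$ are the periodic vertices and the midpoints between free vertices. The \emph{chambers} are the free vertices and the midpoints between periodic vertices. Every edge $\ep=(w,R)$ of $\ST$ joins a wall to a chamber. We attach a chain $C_\ep$ to it as follows.

If $w$ is periodic, the strips over $Z_w$ cut $\widetilde M$ into regions, one for each edge $\ep$ at $w$. Each region is bounded by the Birkhoff plane of a chain $C_\ep\subset Z_w$. Distinct edges give distinct chains, since their stabilizers are not commensurable. If $R$ is free, $C_\ep$ is the chain of Theorem \ref{thm:free}. This chain contains switches, so by (O3) it is the only chain invariant under its edge group, and the definitions from the two ends of an edge of $\TT$ agree. For a wall $w$ between free vertices, we let $Z_w$ be this chain.

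If $R$ lies between periodic vertices $w$ and $w'$, its two chains are fixed by the independent elements $h_w$ and $h_{w'}$. By (O3) they are the two chains of a scalloped region, which we denote by $\Omega_R=A^s_R\times A^u_R$.

Let $\Pi_\ep$ be a Birkhoff plane of $C_\ep$. A lozenge of $C_\ep$ is an \emph{exit} of $R$ if its orbits cross $\Pi_\ep$ from the side of $R$ to the side of $w$, and an \emph{entrance} of $R$ otherwise. We always regard a lozenge as an edge of a specified tree $Z_w$. All these data are canonical, so they are $\Gamma$-equivariant.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item[(i)] A lozenge of $Z_w$ lies in $C_\ep$ for exactly two edges $\ep$ at $w$. It is an exit of one of the two chambers and an entrance of the other.
\item[(ii)] In any chain $C_\ep$, consecutive exits share a stable side and consecutive entrances share an unstable side.
\item[(iii)] The intervals $I^s(X)$ of the exits $X$ of a chamber $R$ are bounded, disjoint, and have dense union in $A^s_R$. If $E$ is an entrance of $R$, then $I^s(E)\subset A^s_R$ either misses $I^s(X)$ or contains it, and in the second case $I^u(E)\subset I^u(X)$. The same holds after exchanging $s$ with $u$ and exits with entrances.
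\item[(iv)] The set $\Omega_R$ is the interior of the closure, in $A^s_R\times A^u_R$, of the union of the exits of $R$.
\item[(v)] Every point of $\OO$ is a vertex of some $Z_w$ or lies in some $\Omega_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear for a wall between free vertices. For a periodic wall, each strip lies in a separating plane made of strips, so its two sides face different regions.

For free chambers, (ii)--(iv) are read off from Theorem \ref{thm:free}. For a scalloped chamber it suffices to check that the lozenges $I_i\times A^u_R$ are the exits and the lozenges $A^s_R\times J_j$ are the entrances. Near a corner, orbits in a quadrant travel from its stable side towards its unstable side. So if two lozenges of $Z_w$ share a stable side, the past sides of their strips face the same region. The chain $(I_i\times A^u_R)_i$ therefore bounds a region that lies on the past side of each of its strips. Since distinct edges at $w$ have distinct chains, this is the region of $R$. The entrances are treated in the same way.

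For (v), let $q$ be an orbit that is not a vertex of any $Z_w$ and lies in no $\Omega_R$. Then $q$ misses every $\Pi_\ep$. Direct each edge $\ep$ towards the side containing $q$. The planes $\Pi_\ep$ can be chosen uniformly close to the JSJ planes, so all edges far from some fixed vertex point towards that vertex. Following the arrows, we therefore reach a vertex $x$ at which all edges point inwards.

This vertex is not a wall, because the complement of the strips over $Z_x$ is the union of the far sides of its planes. It is not a free chamber, because $q$ would then lie in the core. Suppose that it is a scalloped chamber. Its two planes lie over the union of $\Omega_x$ and the corners of its two chains, which is a contractible set not containing $q$. So they are equivariantly homotopic in the complement of $q$, and $q$ cannot lie between them. This is a contradiction.
\end{proof}

\section{Gluing pieces}

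Let $\phi$ and $\phi'$ have the same periodic vertices, and hence the same tree $\ST$. Primes will refer to $\phi'$. A \emph{matching} at a vertex $x$ of $\ST$ is a $\Gamma_x$-equivariant family $\psi_x$ of isomorphisms $C_\ep\to C'_\ep$, $L\mapsto L'$, one for each edge $\ep$ at $x$. It must preserve exits and entrances and satisfy the following condition.
\begin{itemize}
\item If $x$ is a wall, the maps are restrictions of one isomorphism $Z_x\to Z'_x$.
\item If $x$ is a chamber, there are homeomorphisms $f^s_x\colon A^s_x\to A'^s_x$ and $f^u_x\colon A^u_x\to A'^u_x$ that carry $I^s(L)$ onto $I^s(L')$ and $I^u(L)$ onto $I^u(L')$ for each exit or entrance $L$. They respect the orientations given by corresponding orderings of corners. They need not be equivariant.
\end{itemize}
Matchings can be composed and inverted. If they exist at all vertices, they can be chosen $\Gamma$-equivariantly. The \emph{defect} at $\ep=(w,R)$ is then $\delta_\ep=\psi_R^{-1}\psi_w$, an automorphism of $C_\ep$ commuting with $\Gamma_\ep$.

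\begin{theorem}\label{thm:glue}
Suppose there is an equivariant family of matchings between $\phi$ and $\phi'$ in which each defect $\delta_\ep$ is induced by a central element $z_\ep$ of $\Gamma_\ep$. Then $\phi$ and $\phi'$ are orbit equivalent.
\end{theorem}

\begin{proof}
We first remove the defects. Choose the $z_\ep$ equivariantly. Define elements $c_x\in\Gamma$ by setting $c_x=1$ at a base vertex and $c_w=c_Rz_\ep^{-1}$ for each edge $\ep=(w,R)$. Then $\theta(g)=c_{gx}\,g\,c_x^{-1}$ is independent of $x$. It is an automorphism of $\Gamma$, namely a product of Dehn twists, and it acts on $\ST$ by $x\mapsto c_xx$. The maps $c_x\psi_x$ form an equivariant family of matchings from $\phi$ to $(\phi')^\theta$ with trivial defects. So we may assume that all defects are trivial. There is then a single equivariant bijection $L\mapsto L'$, with a correspondence of corners.

If $E$ is an entrance and $X$ an exit of one chamber, and $I^s(X)\subset I^s(E)$, we call $X$ a \emph{successor} of $E$. An \emph{itinerary} from $R$ is a finite or infinite sequence $L_1,L_2,\dots$ in which $L_1$ is an exit of $R$ and $L_{n+1}$ is a successor of $L_n$. Its terms are the \emph{descendants} of $R$. The bijection $L\mapsto L'$ preserves these notions. A lozenge meets its successors, so they lie in different walls. An infinite itinerary therefore traces a ray in $\ST$. We say that a stable leaf \emph{follows} it if the leaf belongs to every $I^s(L_n)$.

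\begin{claim}\label{cl:itinerary}
Two infinite itineraries followed by the same leaf eventually agree, up to a shift of indices. The leaves following a given infinite itinerary do not contain an open interval.
\end{claim}

Let $\ell$ follow $(L_n)$, let $\xi$ be the end of its ray, and take $p\in\ell\cap L_1$. The intervals $I^u(L_n)$ increase, so $p$ lies in every $L_n$. Thus the orbit $p$ crosses the plane of each edge of the ray exactly once, in the direction of $\xi$. Its forward half therefore converges to $\xi$ when projected to the tree. All orbits in $\ell$ are forward asymptotic, so $\xi$ depends only on $\ell$. Hence two itineraries followed by $\ell$ eventually visit the same chambers. Since $\ell$ meets at most one exit of each chamber, they eventually agree.

Now suppose that an open interval $U$ of leaves follows $(L_n)$. An element of $\Gamma_0$ that fixes a leaf of $U$ fixes $\xi$, so it lies in the cyclic stabilizer of $\xi$. By (O2), some $g\neq1$ in this group fixes two leaves of $U$. It then acts as an increasing homeomorphism on the segment of leaves between them. A dense set of leaves in the segment are fixed by nontrivial powers of $g$, and so by $g$ itself. Thus $g$ fixes the whole segment, contradicting (O2). This proves the claim.

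\begin{claim}\label{cl:homeo}
For each chamber $R$ there is a unique homeomorphism $H^s_R\colon A^s_R\to A'^s_R$ carrying $I^s(L)$ onto $I^s(L')$ for every descendant $L$. These maps form an equivariant family. If $X$ is an exit of $R$ and an entrance of $R^+$, then $H^s_R=H^s_{R^+}$ on $I^s(X)$.
\end{claim}

Let $D_R\subset A^s_R$ be the set of endpoints of the intervals of descendants. By Lemma \ref{lem:structure}(iii), an open interval missing $D_R$ would follow an infinite itinerary. So $D_R$ is dense, and likewise $D'_R$ is dense.

Put $f^{(0)}_R=f^s_R$. Define $f^{(n+1)}_R$ to be $f^s_R$ outside the intervals of the exits, and to be $f^{(n)}_{R^+}$ on the interval of an exit $X$ leading to $R^+$. By induction and Lemma \ref{lem:structure}(iii), $f^{(n)}_R$ is a homeomorphism with the properties required of $f^s_R$. It also carries $I^s(L)$ onto $I^s(L')$ whenever $L$ is one of the first $n$ terms of an itinerary from $R$. The sequence $f^{(n)}_R$ is therefore eventually constant at each point of $D_R$. Its limit is a monotone bijection $D_R\to D'_R$, which extends to the required $H^s_R$. Uniqueness follows from the density of $D_R$, and equivariance follows from uniqueness. Finally, $H^s_R$ and $H^s_{R^+}$ agree on the dense subset $D_{R^+}\cap I^s(X)$ of $I^s(X)$. This proves the claim.

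Reversing time gives maps $H^u_R$ in the same way. The map $H^s_R$ agrees with $f^s_R$ outside the intervals of the exits, and $H^u_R$ agrees with $f^u_R$ outside those of the entrances. Hence $H_R=H^s_R\times H^u_R$ takes each exit $X$ onto $X'$. By Lemma \ref{lem:structure}(iv), it restricts to a homeomorphism $\Omega_R\to\Omega'_R$.

\begin{claim}
For any chambers $R$ and $S$, the maps $H_R$ and $H_S$ agree on $\Omega_R\cap\Omega_S$.
\end{claim}

By Lemma \ref{lem:structure}(iii) and Baire's theorem, a residual set of leaves of $A^s_R$ follow infinite itineraries from $R$. The same holds for $S$, and for unstable leaves. So for a dense set of points $p\in\Omega_R\cap\Omega_S$, the stable leaf of $p$ follows infinite itineraries from both $R$ and $S$, and the unstable leaf does so in reversed time. By Claims \ref{cl:itinerary} and \ref{cl:homeo}, the points $H_R(p)$ and $H_S(p)$ then lie on the same stable leaf and on the same unstable leaf. They are therefore equal, and the claim follows by continuity.

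The same applies to the inverse maps, so we obtain an equivariant homeomorphism $H\colon\bigcup\Omega_R\to\bigcup\Omega'_R$. By Lemma \ref{lem:structure}(v), the complement of $\bigcup\Omega_R$ consists of lifts of finitely many periodic orbits. It is thus closed and discrete, and it is empty or infinite. Its points correspond to the isolated ends of $\bigcup\Omega_R$ in the second case, and likewise for $\phi'$. So $H$ extends to an equivariant homeomorphism $\OO\to\OO'$. It respects the foliations off a discrete set, hence everywhere, and (O1) completes the proof.
\end{proof}

\section{Finiteness}

\subsection{Counting lozenges}
Let $e$ be an edge of $\TT$ at a free vertex $v$. Define $r_v\colon G_e\to\Z$ by $\rho(g)J=J+r_v(g)$, where $J$ is any gap of $e$. Then $r_v(h_v)=k_v$, and $\ker r_v$ is the stabilizer in $G_e$ of each lozenge in the chain of $e$. If the other end $w$ of $e$ is periodic, then $r_v(h_w)=0$. If $w$ is free, then $r_w=\kappa_e r_v$, where $\kappa_e=\pm1$ compares the directions that $v$ and $w$ give to the chain.

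Let $c_e\in G_e$ be the oriented boundary curve of $\Sigma_v\times\{*\}$. The Euler number of a Fuchsian representation \cite{Gol} gives
\begin{equation}\label{eq:euler}
\sum_e r_v(c_e)=\eta\,\chi(\Sigma_v),
\end{equation}
where the sum is over the boundary tori of the piece and $\eta=\pm1$ is a universal sign.

\begin{lemma}\label{lem:sign}
If both ends $v,w$ of $e$ are free, then no gap of $e$ is cut, and $k_v$ and $k_w$ have the same sign.
\end{lemma}

\begin{proof}
Two consecutive exits of one chamber would be consecutive entrances of the other. They would share two sides by Lemma \ref{lem:structure}(ii), which is impossible. So no gap is cut.

Let $\omega_v$ be the intersection form on $G_e$ with $\omega_v(c_e,h_v)=1$. Then $\omega_w=-\omega_v$. Let $s_v$ be the generator of $\ker r_v$ with $\omega_v(s_v,h_v)>0$. Evaluating on $s_v$ and $h_v$ shows that $\omega_v(s_v,\cdot)$ is a positive multiple of $k_vr_v$.

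The element $s_v$ projects to a positive power of $c_e$. So in $A^s_v$ it pushes the interval of each exit in the chain upwards, and that of each entrance downwards. Passing from $v$ to $w$ exchanges exits with entrances, and multiplies the orientations of these intervals by $\kappa_e$. Hence $s_w=-\kappa_es_v$. It follows that $\omega_w(s_w,\cdot)=\kappa_e\,\omega_v(s_v,\cdot)$ is a positive multiple of $k_vr_w$. It is also a positive multiple of $k_wr_w$.
\end{proof}

\begin{proposition}\label{pro:bound}
As $\phi$ ranges over the pseudo-Anosov flows on $M$, each $k_v$ and each $r_v\colon G_e\to\Z$ takes finitely many values. The number of $\Gamma_0$-orbits of lozenges in the trees $Z_w$ is bounded.
\end{proposition}

\begin{proof}
There are finitely many choices for the set of free pieces of $M_0$, the signs of the $k_v$, and the signs $\kappa_e$. Let $\phi$ and $\phi'$ give the same choices. Let $V$ be a component of the subgraph spanned by the free pieces in the JSJ graph of $M_0$. By \eqref{eq:euler},
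\[
\eta\sum_{v\in V}\chi(\Sigma_v)(k'_v-k_v)=\sum_{v\in V}\sum_e\bigl(r_v(c_e)r'_v(h_v)-r_v(h_v)r'_v(c_e)\bigr).
\]
Each term on the right is the form $r_v\wedge r'_v$ evaluated on an oriented boundary torus. If the neighboring piece $w$ is periodic, the term is zero, since $r_v$ and $r'_v$ both vanish on $h_w$. If $w$ is free, then $r_w\wedge r'_w=r_v\wedge r'_v$, and the two terms of that torus cancel because its two orientations are opposite. So the sum is zero.

By Lemma \ref{lem:sign}, all $k_v$ and $k'_v$ with $v\in V$ have one sign. Therefore
\[
\sum_{v\in V}|\chi(\Sigma_v)|\,|k'_v|=\sum_{v\in V}|\chi(\Sigma_v)|\,|k_v|.
\]
Fixing $\phi$, this bounds every $k'_v$. On $G_e$, the map $r_v$ is determined by $r_v(h_v)=k_v$ and $r_v(h_w)\in\{0,\pm k_w\}$, so it too takes finitely many values.

The chain of $e$ has at most $2|k_v|$ switches modulo $G_e$. In a wall between free vertices, every corner is a switch. For a periodic wall $w$, the graph $Z_w/F_w$ has Euler characteristic $\chi(\Sigma_w)$ and no vertex of valence one. So it has at most $2|\chi(\Sigma_w)|$ vertices of valence three or more. At a vertex of valence two, the two lozenges are consecutive in the chains of the same two chambers. If they were both exits of one of these chambers, they would both be entrances of the other, and would share two sides. So the vertex is a switch of a free chamber. The number of vertices of $Z_w/F_w$ is therefore bounded, and so is the number of edges.
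\end{proof}

\subsection{Changing the marking}
Let $v$ be a vertex of $\TT$ and put $h=h_v$. The subgroup $\langle h\rangle$ is normal in $\Gamma_v$, and we define $\sigma\colon\Gamma_v\to\{\pm1\}$ by $ghg^{-1}=h^{\sigma(g)}$. We write $\Z_\sigma$ for the corresponding module. For an edge $\ep$ of $\ST$, the group $\Gamma_\ep$ is torsion-free and virtually $\Z^2$. So it is $\Z^2$ or the Klein bottle group.

Call an automorphism of $\Gamma_v$ \emph{extendable} if on each $\Gamma_\ep$, for $\ep$ an edge of $\ST$ at $v$, it agrees with conjugation by an element of $\Gamma_v$. Such an automorphism extends to an automorphism $\theta$ of $\Gamma$ that acts by conjugations on the vertex groups in the other orbits; see \cite{Lev}. At those other vertices, $\phi^\theta$ matches $\phi$.

\begin{lemma}\label{lem:freematch}
If $v$ is free, then $\Gamma_v$ acts on $K\subset A^s_v$ by monotone lifts of its action on the limit set $\partial F_v$. Two flows match at $v$ if they give the same action on $K$ and cut each gap into the same numbers of intervals.
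\end{lemma}

\begin{proof}
The set $K$ is the unique minimal set of the normal subgroup $G_v$, so it is invariant. For $1\ne f\in F_v$, consider the preimage in $K$ of the attracting point of $f$. It is the set of attracting fixed points of elements of $G_v$ that project to positive powers of $f$. This description is compatible with conjugation, and such points are dense in $K$. The first statement follows.

For the second, extend the identity of $K$ to homeomorphisms $f^s_v$ and $f^u_v$ that match the cuts. By Theorem \ref{thm:free}(c), they induce isomorphisms of chains with the required properties. These are equivariant, because an isomorphism of chains is determined by its effect on the exits, and the action of $\Gamma_v$ on the exits is determined by its action on $K$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $Q=\Gamma_v/\langle h\rangle$ and $Q_\ep=\Gamma_\ep/\langle h\rangle$. Let $\mathcal A$ be the group of automorphisms of $Q$ that permute the $Q_\ep$. All elements of some finite index subgroup $\mathcal A_0\subset\mathcal A$ lift to extendable automorphisms of $\Gamma_v$.
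\end{lemma}

\begin{proof}
The group $Q$ has a free subgroup of index dividing $N$, so $N$ annihilates $H^2(Q;\Z_\sigma)$. Hence $\Gamma_v$ embeds with index $N$ in $E=\langle h^{1/N}\rangle\rtimes Q$. Pass to a finite index subgroup of $\mathcal A$ that preserves $\sigma$ and each conjugacy class of subgroups $Q_\ep$. It acts on $E$ through the second factor. Since $E$ has finitely many subgroups of index $N$, a further finite index subgroup preserves $\Gamma_v$.

This last group preserves the conjugacy class of $\Gamma_\ep$, which is its own normalizer in $\Gamma_v$. So it maps to $\Out(\Gamma_\ep)$, and we claim that the image is finite. The Klein bottle group has finite outer automorphism group. If $\Gamma_\ep\cong\Z^2$, then $h^{1/N}$ centralizes the subgroup $1\rtimes Q_\ep$. The induced automorphisms of $\Gamma_\ep$ then preserve the two independent cyclic subgroups $\langle h\rangle$ and $\Gamma_\ep\cap(1\rtimes Q_\ep)$, so they form a finite group. Let $\mathcal A_0$ be the intersection of the kernels, over the finitely many orbits of edges.
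\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\phi_1,\phi_2,\dots$ be pseudo-Anosov flows on $M$. We show that two of them are orbit equivalent. We may pass to subsequences, renumber, and replace any $\phi_i$ by some $\phi_i^\theta$. We may thus assume that all the flows have the same tree $\ST$. We arrange that they match at each of the finitely many orbits of vertices in turn. The extendable automorphisms used at one orbit do not disturb the others.

\smallskip
\noindent\emph{Free vertices.} Let $\rho_i$ be the action of $\Gamma_v$ on $K$ given by $\phi_i$. By Lemma \ref{lem:freematch}, we have $\rho_i(g)=\tau^{c_i(g)}\rho_1(g)$ for a cocycle $c_i\colon\Gamma_v\to\Z_\sigma$. By Proposition \ref{pro:bound}, we may assume that $k=k_v$ and all the maps $r_v$ are independent of $i$. Then $c_i$ belongs to the finitely generated abelian group $\mathcal C$ of cocycles that vanish on every $G_e$ at $v$. After passing to a subsequence and renumbering, $c_i=kNd_i$ with $d_i\in\mathcal C$.

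Put $\theta_i(g)=h^{Nd_i(g)}g$. This is an automorphism of $\Gamma_v$, since $d_i(h)=0$, and it satisfies $\rho_1\circ\theta_i=\rho_i$. The cocycle $d_i$ vanishes on a subgroup of $\Gamma_\ep$ of index dividing $N$, so $Nd_i$ is a coboundary on $\Gamma_\ep$. Thus $\theta_i$ acts on $\Gamma_\ep$ as conjugation by a power of $h$, and it is extendable. Pulling back by its inverse, we may assume $\rho_i=\rho_1$.

There are finitely many orbits of gaps, and by Proposition \ref{pro:bound} each gap is cut into a bounded number of intervals. Along a subsequence these numbers are constant, and Lemma \ref{lem:freematch} gives matchings.

\smallskip
\noindent\emph{Periodic vertices.} The group $Q=\Gamma_v/\langle h\rangle$ acts on the tree $Z_v(\phi_i)$. The stabilizers have order at most $N$, and the number of orbits of edges is bounded. After subdividing edges, the quotient graphs of groups therefore fall into finitely many isomorphism classes. So we may assume there are isomorphisms $Z_v(\phi_1)\to Z_v(\phi_i)$ that are equivariant with respect to automorphisms $\alpha_i$ of $Q$.

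The chains, with their exits and entrances, are determined by a local rule. For each lozenge, each of its two roles and each of its corners, the rule names the next lozenge and its role. A locally finite tree with a cocompact action has only finitely many invariant rules of this kind. So we may assume that our isomorphisms preserve chains, exits and entrances. Then $\alpha_i\in\mathcal A$, because the $Q_\ep$ are the stabilizers of the chains. Passing to a subsequence within one coset and renumbering, we get $\alpha_i\in\mathcal A_0$. Pulling back by the lifts of Lemma \ref{lem:lift} gives matchings.

\smallskip
\noindent\emph{Midpoints.} Let $x$ be the midpoint of $e$. The group $G_e$ acts by translations on each chain at $x$. By Proposition \ref{pro:bound} there are finitely many possibilities for this action: its kernel is $\ker r_v$ or is generated by a fiber, and it has a bounded number of orbits. Up to isomorphism, each such action has finitely many extensions to the stabilizer of the chain in $\Gamma_x$. Each extension admits finitely many equivariant choices of exits and entrances.

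For a wall there are no other data. For a scalloped chamber, no element of $\Gamma_x$ exchanges the two chains, since one consists of exits and the other of entrances. The corners of each chain lie alternately at the two ends of the other chain, and the only further data are these two correspondences. In both cases the flows match along a subsequence.

\smallskip
\noindent\emph{Defects.} We now have equivariant matchings from $\phi_1$ to each $\phi_i$. Their defects $\delta_\ep^i$ lie in the centralizer of $\Gamma_\ep$ in the automorphism group of the line $C_\ep(\phi_1)$. If some element of $\Gamma_\ep$ reverses this line, the centralizer is finite. Otherwise $\Gamma_\ep$ acts cocompactly by translations. Then some central element acts nontrivially, whether $\Gamma_\ep$ is $\Z^2$ or the Klein bottle group. In either case the image of the center has finite index in the centralizer.

Hence there are $i\neq j$ such that $\delta^j_\ep(\delta^i_\ep)^{-1}$ is induced by a central element of $\Gamma_\ep$ for every $\ep$. These elements induce the defects of the composite matchings from $\phi_i$ to $\phi_j$. By Theorem \ref{thm:glue}, the two flows are orbit equivalent.
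\end{proof}

\section{Two trefoils}

Let $X$ be the trefoil exterior, with group $\pi=\langle a,b\mid a^2=b^3\rangle$ and fiber $h=a^2$. Orient the meridian $\mu$ and the longitude $\lambda$ so that $h=6\mu+\lambda$ in $H_1(\partial X)$. For $A\in\mathrm{GL}(H_1(\partial X))$ with $Ah\neq\pm h$, the manifold $M_A=X\cup_AX$ is a graph manifold. Call a pair $(j,j')\in\Z^2$ \emph{admissible} if
\[
A(\mu-j\lambda)=\pm(\mu-j'\lambda)\qquad\text{and}\qquad\sgn\bigl((1+6j)(1+6j')\bigr)=-\det A .
\]

\begin{theorem}\label{thm:trefoil}
If $A^2\neq\pm I$, the orbit equivalence classes of Anosov flows on $M_A$ are in bijection with the admissible pairs. If $A^2=\pm I$, they are in bijection with the admissible pairs modulo $(j,j')\sim(j',j)$.
\end{theorem}

\begin{proof}
Let $\phi$ be an Anosov flow on $M_A$.

\begin{claim}
Both pieces are free.
\end{claim}

Suppose that $v$ is periodic. Then $b$ acts on $Z_v$ with finite order, so $b^2$ fixes a vertex. As the flow has no singular orbit, $b^4$ fixes the four quadrants there. An element that fixes one quadrant at a point fixes them all, so by induction $b^4$ fixes the whole tree. Then so does $ab^4a^{-1}$. These two elements do not commute, which contradicts (O2) and proves the claim.

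The group $\pi/\langle h\rangle=\Z/2*\Z/3$ is the Fuchsian group of a disc with two cone points and geodesic boundary. For a suitable orientation of $\partial\HH^2$, it has a standard lift $\rho_0$ for which $\rho_0(h)=\tau$ and $\rho_0(\mu)$ has fixed points. Let $\mathrm{ab}\colon\pi\to\Z$ be the abelianization, with $\mathrm{ab}(\mu)=1$. The lifts of the Fuchsian action are exactly the actions
\[
\rho_j(g)=\tau^{\,j\cdot\mathrm{ab}(g)}\rho_0(g),\qquad j\in\Z .
\]
For $\rho_j$, the elements $\mu$, $\lambda$ and $h$ shift the gaps of the boundary torus by $j$, $1$ and $1+6j$ respectively. By Lemma \ref{lem:freematch}, the flow determines lifts $\rho_j$ and $\rho_{j'}$ on the two pieces. We call $(j,j')$ its \emph{type}.

The stabilizer of a lozenge in the chain is generated by $\mu-j\lambda$ on one side and by $\mu-j'\lambda$ on the other. This gives the first condition of admissibility. By (O3), this is the only slope on the torus represented by periodic orbits.

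Give each piece its \emph{natural orientation}: that of the base, followed by the direction of the fiber that translates $K$ positively. This is $\sgn(1+6j)$ times a fixed orientation of $X$. Lemma \ref{lem:sign} says that the natural orientations of the two pieces agree in $M_A$. The fixed orientations agree exactly when $\det A=-1$. So the type is admissible.

\begin{claim}
Flows of the same type are orbit equivalent.
\end{claim}

By Lemmas \ref{lem:sign} and \ref{lem:freematch}, the flows match at both free vertices. Restricting one of these matchings gives a matching at the wall. Each defect commutes with translations and preserves the alternating exits and entrances, so it is a translation by an even number of lozenges. Since $\lambda$ translates by two lozenges, Theorem \ref{thm:glue} proves the claim.

\begin{claim}
Every admissible pair is the type of an Anosov flow.
\end{claim}

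Let $\ell>0$ be small, and give the base orbifold a boundary geodesic of length $\ell/|1+6j|$. Then $\rho_j$ defines a free and proper action of $\pi$ on the universal cover of $T^1\HH^2$, where $\tau$ turns each unit vector through $2\pi$. Let $Y_j$ be the quotient of the part lying over the convex hull of the limit set. By \cite{Wal}, it is a copy of $X$. It carries the geodesic flow, and the class $s=\mu-j\lambda$ is represented by a boundary orbit of length $\ell$. Its natural orientation is the canonical orientation of $T^1\HH^2$, which all isometries of $\HH^2$ preserve. Define $Y_{j'}$ in the same way, and identify the two boundary groups by $A$.

Using isometries, place the two convex hulls on opposite sides of a common boundary geodesic. The plane over this geodesic has coordinates $(x,\vartheta)$, where $x$ is arclength and $\vartheta\in\R$ is the angle with the geodesic. After reflecting if necessary, $s$ acts on both sides by $(x,\vartheta)\mapsto(x+\ell,\vartheta)$. Choose $t=\pm\lambda$ acting on the first side by $(x,\vartheta)\mapsto(x+u,\vartheta+2\pi)$. As $s,t$ form a basis, $t$ acts on the second side by $(x,\vartheta)\mapsto(x+u',\vartheta\pm2\pi)$. The sign is $+$, because the natural orientations agree. Both $u$ and $u'$ are proportional to $\ell$.

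Choose a smooth function $f$ with $f(\vartheta+2\pi)=f(\vartheta)+u'-u$, whose derivative is $O(\ell)$ and is supported in $[\pi/4,3\pi/4]+2\pi\Z$. The shear
\[
F(x,\vartheta)=(x+f(\vartheta),\vartheta)
\]
conjugates the two boundary actions, so gluing by $F$ produces $M_A$. Near the tangent orbits, $F$ is induced by an isometry. Elsewhere the flow crosses the torus transversely, leaving one piece where it enters the other. We therefore get a smooth flow on $M_A$.

Consider the linearized flow on the normal bundle of the orbits, in the unstable and stable frame of the geodesic flow. Inside the pieces it is $\mathrm{diag}(e^T,e^{-T})$ at time $T$. At each crossing of the torus it is multiplied by a matrix within $O(\ell)$ of the identity. By the collar lemma, successive crossings are more than one unit of time apart when $\ell$ is small. For small $\ell$, a crossing followed by the passage to the next one thus maps the cone $|v^s|\leq|v^u|$ strictly into itself and expands it uniformly. The same holds for the complementary cone in backward time. By the cone criterion, as in \cite{HT}, the flow is Anosov. It has a periodic orbit of slope $s$, so its type is $(j,j')$. This proves the claim.

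It remains to compare different types. The self-homeomorphisms of $X$ act on $H_1(\partial X)$ by $\pm I$, and both signs occur. A homeomorphism of $M_A$ preserves the JSJ torus up to isotopy. If it preserves each piece, it preserves slopes and hence types. A homeomorphism exchanging the pieces exists exactly when $A^2=\pm I$, and it carries flows of type $(j,j')$ to flows of type $(j',j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
For $n\geq1$, let $A\mu=\mu+n\lambda$ and $A\lambda=\lambda$. Then $\det A=1$ and $A^2\neq\pm I$. A pair is admissible exactly when $j'=j-n$ and $j'<0\leq j$. This gives $j=0,\dots,n-1$, so $M_A$ has exactly $n$ Anosov flows.

For $n=0$, let $A\mu=\mu+\lambda$ and $A\lambda=-\lambda$. An admissible pair would satisfy $j+j'=-1$, with $j$ and $j'$ both negative or both nonnegative. There is no such pair.
\end{proof}

\begin{remark}
The longitude in \cite{CP} is the opposite of ours, so the manifold $M_n$ of that paper is given by $A\mu=\mu-2n\lambda$ and $A\lambda=-\lambda$. Here $A^2=I$, and the admissible pairs are $(j,2n-j)$ with $0\leq j\leq 2n$. Thus $M_n$ has exactly $n+1$ Anosov flows, and the list of Clay and Pinsky is complete. By contrast, if $A\lambda\neq\pm\lambda$, the first condition of admissibility has at most two solutions. So a graph manifold $M_A$ that is a rational homology sphere has at most two Anosov flows.
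\end{remark}

\begin{remark}
Our argument uses the explicit models of the flow in Seifert pieces. It does not prove the Finiteness Conjecture for toroidal manifolds that have a hyperbolic JSJ piece.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bar95} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{Bar96} T. Barbot, \emph{Flots d'Anosov sur les vari\'et\'es graph\'ees au sens de Waldhausen}, Ann. Inst. Fourier 46 (1996).

\bibitem{BF13} T. Barbot and S. Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. 17 (2013).

\bibitem{BF15} T. Barbot and S. Fenley, \emph{Classification and rigidity of totally periodic pseudo-Anosov flows in graph manifolds}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem{BF21} T. Barbot and S. Fenley, \emph{Free Seifert pieces of pseudo-Anosov flows}, Geom. Topol. 25 (2021).

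\bibitem{BF22} T. Barbot and S. Fenley, \emph{Orbital equivalence classes of finite coverings of geodesic flows}, arXiv:2205.02495.

\bibitem{BBM} T. Barthelm\'e, C. Bonatti and K. Mann, \emph{Non-transitive pseudo-Anosov flows}, arXiv:2411.03586.

\bibitem{BM24} T. Barthelm\'e and K. Mann, \emph{Orbit equivalences of $\R$-covered Anosov flows and hyperbolic-like actions on the line}, with an appendix joint with J. Bowden, Geom. Topol. 28 (2024).

\bibitem{BM} T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem{BP} T. Barthelm\'e and N. Paulet, \emph{Uniqueness of gluings and virtual finiteness of pseudo-Anosov flows on graph manifolds}, arXiv:2608.13526.

\bibitem{BBY} F. B\'eguin, C. Bonatti and B. Yu, \emph{Building Anosov flows on 3-manifolds}, Geom. Topol. 21 (2017).

\bibitem{BC} J. Bowden and V. Colin, \emph{On the finiteness of Anosov flows on 3-manifolds via contact geometry}, arXiv:2609.03700.

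\bibitem{BoM} J. Bowden and K. Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{CP} A. Clay and T. Pinsky, \emph{Graph manifolds that admit arbitrarily many Anosov flows}, arXiv:2006.09101.

\bibitem{GL} D. Gabai and L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem{Ghys} \'E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems 4 (1984).

\bibitem{Gol} W. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem{HT} M. Handel and W. Thurston, \emph{Anosov flows on new three manifolds}, Invent. Math. 59 (1980).

\bibitem{Heil} W. Heil, \emph{On $P^2$-irreducible 3-manifolds}, Bull. Amer. Math. Soc. 75 (1969).

\bibitem{KL} M. Kapovich and B. Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. 8 (1998).

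\bibitem{Lev} G. Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata 114 (2005).

\bibitem{PS} T. Pinsky and F. Salmoiraghi, \emph{New Anosov flows via bicontact structures}, arXiv:2603.22250.

\bibitem{Plante} J. Plante, \emph{Anosov flows, transversely affine foliations, and a conjecture of Verjovsky}, J. London Math. Soc. 23 (1981).

\bibitem{PoS} O. Pochinka and V. Shmukler, \emph{Infinitely many graph manifolds with unique geometrical piece that admit arbitrarily many Anosov flows}, arXiv:2608.27706.

\bibitem{Wal} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\end{thebibliography}

\end{document}
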